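\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\cusp}{cusp}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
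\DeclareMathOperator{\val}{val}

\title{Multiplicity one theorem modulo $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\FF$ be a non-archimedean local field with residue field $\FF_q$. Over the complex numbers, an irreducible smooth representation of $GL_n(\FF)$ occurs at most once as a quotient of an irreducible smooth representation of $GL_{n+1}(\FF)$.
We find the form this theorem takes for coefficients of any characteristic $\ell\nmid q$. The multiplicity is at most $2^c$, where $c$ counts the cuspidal representations which are invariant under twisting by $|\det|$ and are shared, up to a shift, by the two cuspidal supports. The largest multiplicity is exactly $2^{\lfloor n/e\rfloor}$, where $e$ is the order of $q$ modulo $\ell$.
\end{abstract}
\maketitle

\section{Introduction}
Let $\FF$ be a non-archimedean local field of any characteristic, whose residue field has $q$ elements and characteristic $p$. Let $R$ be an algebraically closed field of characteristic $\ell\neq p$, with a chosen square root of $q$. All representations are smooth, with coefficients in $R$. Put $G_n:=GL_n(\FF)$ and $\nu:=|\det|$. Call an irreducible cuspidal representation $\rho$ \emph{fixed} if $\rho\nu\cong\rho$. Our main result is:

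\begin{theorem}\label{goal}
Let $\pi$ and $\tau$ be irreducible representations of $G_{n+1}$ and $G_n$. Let $c$ be the number of fixed cuspidal representations, counted with multiplicity, in the intersection of the cuspidal supports of $\pi\nu^{1/2}$ and $\tau$. Then
$$\dim\Hom_{G_n}(\pi,\tau)\leq 2^{c}.$$
In particular, the dimension is at most $1$ if one of the two cuspidal supports has no fixed member.
\end{theorem}

For $R=\mathbb C$ there are no fixed cuspidal representations, and this is the multiplicity one theorem. It is due to \cite{AGRS} when $\FF$ has characteristic zero and to \cite{AAG} otherwise. Proofs by invariant distributions in positive characteristic are given in \cite{M1} and \cite{M2}, and a proof by derivatives in \cite{Ch}. For $\ell>0$, the case of trivial $\tau$ is studied in \cite{SV}, where the distinguished $\pi$ are classified for $q\not\equiv1 \bmod \ell$ and examples of multiplicity two are found for $q\equiv 1 \bmod\ell$. Rankin--Selberg integrals modulo $\ell$ are developed in \cite{KM}. We know of no earlier multiplicity one theorem for general $\pi$ and $\tau$ in non-banal characteristic.

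Theorem \ref{goal} gives multiplicity one for a large class of representations, with no condition relating $\ell$ to $n$:
\begin{corollary}\label{iwahori}
Assume that $q\neq1$ in $R$. If $\pi$ or $\tau$ embeds in a principal series, for instance if it has a non-zero Iwahori-fixed vector, then $\dim\Hom_{G_n}(\pi,\tau)\leq1$.
\end{corollary}

It also leads to the optimal bound for all pairs. Let $e\leq\infty$ be the order of $q$ in $R^\times$.
\begin{theorem}\label{sharp}
The maximum of $\dim\Hom_{G_n}(\pi,\tau)$ over all irreducible $\pi$ and $\tau$ is $2^{\lfloor n/e\rfloor}$. Thus $(G_{n+1},G_n)$ has multiplicity one over $R$ if and only if $|GL_n(\FF_q)|\neq0$ in $R$.
\end{theorem}

In Section \ref{prelim} we define the Rankin--Selberg multiplicity $m(\pi,\pi')$ for representations of $G_a$ and $G_b$, where $a,b\geq0$ are arbitrary. It satisfies $m(\pi,\tau^\vee)=\dim\Hom_{G_n}(\pi,\tau)$, and for $a=b$ it is the multiplicity of the Fourier--Jacobi model. Both theorems are cases of the following one:

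\begin{theorem}\label{main}
Let $\pi,\pi'$ be irreducible representations of $G_a,G_b$. Then $m(\pi,\pi')\leq2^c$, where $c$ is the number of fixed members of the multiset $\cusp(\pi\nu^{1/2})\cap\cusp(\pi'^\vee)$. The maximum of $m(\pi,\pi')$ is $2^{\lfloor\min(a,b)/e\rfloor}$.
\end{theorem}

Two features of the complex proofs are lost when $n\geq e$. The Gelfand--Kazhdan criterion gives the same conclusion for all pairs, so Theorem \ref{sharp} rules it out. The induction in \cite{Ch} begins with an extreme member of a cuspidal line $\{\rho\nu^i\}$, and modulo $\ell$ these lines are cycles.

In Section \ref{reduction} we reduce to a single line and construct the extremal examples. In Section \ref{moving} we treat lines of length at least two, by passing to an explicit ideal of Laurent polynomials on which two affine Hecke algebras act. The main point is that this ideal has a multiplicity free head, even at a root of unity. We prove this in Appendix \ref{wheels} by a highest weight argument, which needs no ordering of the line. In Section \ref{fixed} we treat lines of length one, using Weyl filtrations.

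The use of two Bernstein--Zelevinsky filtrations exchanged by transposition comes from \cite{Ch}. Adding a cuspidal factor in general position is a device from \cite{GGP} and \cite{Ch}. Wheel conditions and their study by specialization go back to \cite{FO}; see \cite{Ka} for non-symmetric polynomials. The permutation modules of Section \ref{fixed} also govern the modular theta correspondence of type II, see \cite{Dr}.

\section{Preliminaries}\label{prelim}
\begin{notation}
Cuspidal representations are assumed irreducible. We write $\times$ for normalized induction from upper triangular parabolic subgroups, $r_{k,j}$ for the corresponding normalized Jacquet functor, and $\Wh$ for Whittaker coinvariants. The derivative $\Pi^{(j)}$ is obtained by applying $\Wh$ to the second block of $r_{k,j}\Pi$. A \emph{line} is a set $\{\rho\nu^i\,|\,i\in\ZZ\}$, where $\rho$ is a cuspidal representation of some $G_d$. We call $d$ its degree. Let $\theta(g):=(g^t)^{-1}$, so that $(\Pi_1\times\Pi_2)^\theta\cong\Pi_2^\theta\times\Pi_1^\theta$.

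Fix a uniformizer $\varpi$. An unramified character $\chi$ is \emph{in general position} if $\chi(\varpi)$ avoids finitely many cosets of $q^\ZZ$, which may depend on everything chosen before $\chi$. Such characters exist because $R^\times/q^\ZZ$ is infinite.

We write $H_i(G,-)$ for the derived functors of coinvariants. Since $p\in R^\times$, Shapiro's lemma and the Hochschild--Serre spectral sequence hold as over $\mathbb C$, unipotent groups have no higher homology, and the center acts trivially on homology.
\end{notation}

We use the following known results.
\begin{theorem}[see \cite{V1}, \cite{V2}, \cite{MS1}, \cite{Da}]\label{basic}
\leavevmode
\begin{enumerate}
\item Induction and Jacquet functors are exact, preserve finite length, and satisfy the geometric lemma and both adjunctions. An irreducible $\pi$ is a subrepresentation, and also a quotient, of a product of cuspidal representations. The multiset $\cusp(\pi)$ of the factors depends only on $\pi$.
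\item A product of irreducible representations with cuspidal supports in distinct lines is irreducible and independent of the order. Every irreducible $\pi$ is such a product $\prod_\cL\pi_\cL$.
\item The theory of derivatives of \cite[\S\S3--4]{BZ} holds over $R$. For irreducible $\pi$ we have $\dim\Wh(\pi)=\dim\Wh(\pi^\vee)\leq1$, with equality if $\pi$ is cuspidal.
\item If $\rho$ is cuspidal and not fixed, then $\rho\times\rho\nu$ has an irreducible subrepresentation $Z$ with $\Wh(Z)=0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[see \cite{MS2}, \cite{V2}]\label{types}
Let $\rho$ be a cuspidal representation of $G_d$.
\begin{enumerate}
\item The restriction of $\rho$ to $\ker(\val\det)$ is a sum of $f$ inequivalent irreducible representations, for some $f\geq1$, and $\rho$ is induced from a representation $\rho^0$ of $\{g\,|\,\val\det g\in f\ZZ\}$.
\item Let $U$ be the representation over $R[x^{\pm1}]$ induced from $\rho^0\otimes x^{(\val\det)/f}$. As an $R$-representation, it is compactly induced from a maximal simple type. It is projective if $q^f\neq1$ in $R$.
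\item The algebra $\End(U^{\times a})$ is the affine Hecke algebra of $GL_a$ with parameter $q^f$. Its Bernstein generators are the variables $x_i^{\pm1}$ of the $a$ factors, and the operators $\mathsf T_i$ induced by one element $\mathsf T\in\End(U\times U)$ placed in positions $i,i+1$.
\item The functor $\Hom(U^{\times a},-)$ is exact on subquotients of finite sums of copies of $U^{\times a}$. It sends irreducible quotients of $U^{\times a}$ to simple finite-dimensional modules.
\end{enumerate}
\end{theorem}
For the projectivity in (2), recall that the type is $\kappa\otimes\sigma$, where $\sigma$ is inflated, along a pro-$p$ kernel, from a cuspidal representation of a group $GL_r(\FF_Q)$ with $Q^r=q^f$. For $\ell>0$, the latter lifts to a representation of dimension $\prod_{i<r}(Q^i-1)$, which has defect zero if $\ell\nmid Q^r-1$.

Let $P_N\subset G_N$ be the mirabolic subgroup, and let $\Phi^\pm,\Psi^\pm$ be the normalized functors of \cite[\S3]{BZ}. For a representation $\Pi$ of $G_a$ and $N>a$ put
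$$\Pi^\natural:=\ind_{G_a}^{P_{a+1}}(\Pi\nu^{-1/2}),\qquad \Pi^{[N]}:=(\Phi^+)^{N-a-1}\Pi^\natural,$$
where $\ind$ is unnormalized compact induction. For representations $X,X'$ of $P_N$ put $\{X,X'\}_i:=H_i(P_N,X\otimes X'\nu^{-1/2})$. Shapiro's lemma gives
\begin{equation}\label{shapiro}
\begin{gathered}
\{\Phi^+Y,X\}_i=\{Y,\Phi^-X\}_i,\qquad
\{\Psi^+\sigma,X\}_i=H_i(G_{N-1},\sigma\otimes\Psi^-X\otimes\nu^{1/2}),\\
\{\sigma^\natural,X\}_i=H_i(G_{N-1},\sigma\otimes X).
\end{gathered}
\end{equation}

\begin{definition}
For representations $\Pi,\Pi'$ of $G_a,G_b$ let
$$\la\Pi,\Pi'\ra:=\{\Pi^{[N]},\Pi'^{[N]}\}_0,\qquad m(\Pi,\Pi'):=\dim\la\Pi,\Pi'\ra.$$
This functor is symmetric, right exact, and by \eqref{shapiro} independent of $N>a,b$.
\end{definition}

Let $\omega$ be the action of $G_a$ on the Schwartz space $\Sc(\FF^a)$ by $(g\phi)(u)=\nu(g)^{-1/2}\phi(g^{-1}u)$.

\begin{lemma}\label{pairing}
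\leavevmode
\begin{enumerate}
\item The space $\la\Pi,\Pi'\ra$ has a natural increasing filtration whose $k$-th graded piece, for $0\leq k\leq\min(a,b)$, is a quotient of
$$C_k:=H_0(G_k,\Pi^{(a-k)}\otimes\Pi'^{(b-k)}\nu^{1/2}).$$
If all the corresponding higher homology groups vanish, the pieces are the $C_k$.
\item If $a=b+1$ then $\la\Pi,\Pi'\ra=(\Pi\otimes\Pi')_{G_b}$. If $a=b$ then $\la\Pi,\Pi'\ra=(\Pi\otimes\Pi'\otimes\omega)_{G_a}$, and there is a natural isomorphism $\la\Pi,\Pi'\ra\cong\la\Pi^\theta,\Pi'^\theta\ra$.
\item Let $\Sigma$ be a representation of $G_d$, $d\geq1$, whose proper Jacquet modules vanish. There is a natural map $\Wh(\Sigma)\otimes\la\Pi,\Pi'\ra\to\la\Sigma\times\Pi,\Pi'\ra$, which is an isomorphism on $C_0$.
\item If $\Pi,\Pi'$ have finite length, $\rho$ is cuspidal and $\chi$ is in general position, then $m(\rho\chi\times\Pi,\Pi')=m(\Pi,\Pi')$.
\end{enumerate}
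\end{lemma}
\begin{proof}
We have $\Pi^\natural|_{G_a}=\Pi\otimes\omega$, with the unipotent radical acting by translations. Hence $\Psi^-\Pi^\natural=\Pi$ and $\Phi^-\Pi^\natural=\Pi|_{P_a}$. So $\Pi^{[N]}$ has a filtration with pieces $(\Phi^+)^{N-k-1}\Psi^+(\Pi^{(a-k)})$, $0\leq k\leq a$. Now (1) and (2) follow from \eqref{shapiro} and from the Fourier transform $\omega^\theta\cong\omega$.

By \cite[Proposition 4.13]{BZ}, the restriction $(\Sigma\times\Pi)|_{P_{a+d}}$ contains $(\Sigma|_{P_d})\times\Pi\cong\Wh(\Sigma)\otimes\Pi^{[a+d]}$. This gives an embedding $\Wh(\Sigma)\otimes\Pi^{[N]}\to(\Sigma\times\Pi)^{[N]}$. The pieces of its cokernel are attached to the representations $\Sigma\times\Pi^{(j)}$ of $G_k$, with $k=d+a-j>0$. This proves (3). For $\Sigma=\rho\chi$, the central element $\varpi\in G_k$ does not have the generalized eigenvalue $1$ on $(\Sigma\times\Pi^{(j)})\otimes\Pi'^{(b-k)}\nu^{1/2}$. So the cokernel contributes no homology, which proves (4).
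\end{proof}

\begin{corollary}\label{rank one}
Let $\rho,\rho'$ be cuspidal representations of $G_d$. If $\rho$ is fixed and $\rho'\cong\rho^\vee\nu^{-1/2}$, then $m(\rho,\rho')=2$. Otherwise $m(\rho,\rho')\leq1$.
\end{corollary}
\begin{proof}
Only $C_0$ and $C_d$ can be non-zero, and each has dimension at most one. So $m(\rho,\rho')\leq2$, and equality forces $\rho'\cong\rho^\vee\nu^{-1/2}$. Applying $\theta$, it also forces $\rho'\cong\rho^\vee\nu^{1/2}$. If both conditions hold, the quotient $\nu^{1/2}\oplus\nu^{-1/2}$ of $\omega$, given by $\phi\mapsto(\int\phi,\phi(0))$, provides two independent functionals.
\end{proof}

\section{Reduction to a single cuspidal line}\label{reduction}
\begin{definition}
Let $\sigma,\sigma'$ have finite length. For $k\geq1$, let $X$ be $r_{k,*}\sigma$ or $r_{*,k}\sigma$, viewed as a representation of $G_k$, and let $X'$ be obtained in one of these ways from $\sigma'$. We call $\sigma,\sigma'$ \emph{separated} if $H_0(G_k,X\otimes X'\nu^{\pm1/2})=0$ for all such choices. We call them \emph{strongly separated} if the same holds for all $H_i$.
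\end{definition}

\begin{lemma}\label{open orbit}
Let $\sigma_i,\sigma_i'$ be representations of $G_{n_i}$ of finite length, $i=1,2$. If the pairs $\sigma_1,\sigma_2'$ and $\sigma_1',\sigma_2$ are separated, then
$$m(\sigma_1\times\sigma_2,\sigma_2'\times\sigma_1')\leq m(\sigma_1,\sigma_1')\,m(\sigma_2,\sigma_2').$$
If they are strongly separated, equality holds.
\end{lemma}
\begin{proof}
Let $n=n_1+n_2$ and $V=\FF^n$. The representation $(\sigma_1\times\sigma_2)\otimes(\sigma_2'\times\sigma_1')\otimes\omega$ is the space of sections of an equivariant sheaf on the space of pairs $V_1,V_2\subset V$ with $\dim V_i=n_i$. The representations $\sigma_1,\sigma_2,\sigma_2',\sigma_1'$ are attached to $V_1,V/V_1,V_2,V/V_2$ respectively. The orbits are indexed by $k=\dim (V_1\cap V_2)$. The open orbit $k=0$ has coinvariants $\la\sigma_1,\sigma_1'\ra\otimes\la\sigma_2,\sigma_2'\ra$. It is enough to show that each other orbit has zero $H_0$, respectively zero homology.

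Let $C=V_1\cap V_2$ and $C^+=V_1+V_2$, so that $\dim C=\dim V/C^+=k>0$. Let $Q_i$ be the stabilizer of $V_i$ and let $S=Q_1\cap Q_2$. The orbit contributes the homology of $S$ with coefficients in
$$\sigma_1\otimes\sigma_2\otimes\sigma_2'\otimes\sigma_1'\otimes\omega\otimes\delta_{Q_1}^{1/2}\delta_{Q_2}^{1/2}\delta_S^{-1}.$$
The normal subgroup $1+\Hom(V/C^+,C)$ acts only on $\omega$. Its coinvariants on $\omega$ have the subspace $\Sc((V\setminus C^+)/C)$, obtained by integration along $C$, with quotient $\Sc(C^+)$.

For the first piece consider the normal subgroup $GL(C)\ltimes\Hom(V/C,C)$ of $S$. It acts on this piece by $\nu^{1/2}$, and trivially on $\sigma_2$ and $\sigma_1'$. Coinvariants under its unipotent radical turn $\sigma_1\otimes\sigma_2'$ into $r_{k,*}\sigma_1\otimes r_{k,*}\sigma_2'\otimes\nu^{(n-2k)/2}$. The modulus characters contribute $\nu^{n/2-(n-k)}$ on $GL(C)$. So the homology of this normal subgroup is a sum of copies of
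$$H_*(G_k,r_{k,*}\sigma_1\otimes r_{k,*}\sigma_2'\otimes\nu^{1/2}).$$
For the second piece consider the normal subgroup which fixes $C^+$ pointwise. The same computation, with all exponents negated, gives copies of $H_*(G_k,r_{*,k}\sigma_2\otimes r_{*,k}\sigma_1'\otimes\nu^{-1/2})$. We conclude by the Hochschild--Serre spectral sequence.
\end{proof}

For a line $\cL$, let $\cL^*$ be the line $\{\rho^\vee\nu^{-1/2}\,|\,\rho\in\cL\}$.
\begin{theorem}\label{product}
For irreducible $\pi,\pi'$ we have $m(\pi,\pi')\leq\prod_\cL m(\pi_\cL,\pi'_{\cL^*})$.
\end{theorem}
\begin{proof}
We use induction on the number of lines $\cL$ for which $\pi_\cL$ or $\pi'_{\cL^*}$ has positive degree. Among them choose one, $\cL$, of minimal degree $d$. Write $\pi=\pi_1\times\pi_2$ and $\pi'=\pi_1'\times\pi_2'$, with $\pi_1=\pi_\cL$ and $\pi_1'=\pi'_{\cL^*}$.

Multiply the $\pi_i,\pi_i'$ by characters of $G_1$, chosen successively in general position, to get representations $\sigma_i,\sigma_i'$ with $\deg\sigma_i=\deg\sigma_i'$. By Theorem \ref{basic}(2) and Lemma \ref{pairing}(4), they are irreducible, and the three multiplicities in Lemma \ref{open orbit} are $m(\pi,\pi')$, $m(\pi_1,\pi_1')$ and $m(\pi_2,\pi_2')$. It remains to prove that $\sigma_1,\sigma_2'$ are separated, as the argument for $\sigma_1',\sigma_2$ is the same.

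Suppose that $X\otimes X'\nu^{\pm1/2}$ has a non-zero $G_k$-invariant functional. Decomposing under an open pro-$p$ subgroup of the other block shows that $X$ and $X'$ are direct sums of $G_k$-representations of finite length. Hence $X$ has an irreducible $G_k$-quotient $\kappa$ such that $\kappa^\vee\nu^{\mp1/2}$ is a subquotient of $X'$. By Frobenius reciprocity, applied to the largest $\kappa$-isotypic quotient of $X$, we have $\cusp(\kappa)\subset\cusp(\sigma_1)$. By the geometric lemma, $\kappa$ is a subquotient of a product of some of the $\rho^\vee\nu^{\mp1/2}$ with $\rho\in\cusp(\sigma_2')$.

Each description computes the central character of $\kappa$ at $\varpi$. By general position, no added character occurs in either of them. Thus $\cusp(\kappa)\subset\cL$, while $\kappa$ is a subquotient of a product of cuspidal representations of degree at least $d$ lying outside $\cL$. The Jacquet module of such a product with respect to $G_d^{k/d}$ has no constituent made of members of $\cL$. This is a contradiction.
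\end{proof}

\begin{proposition}\label{examples}
If $e<\infty$ and $re\leq\min(a,b)$, there are irreducible representations $\pi,\pi'$ of $G_a,G_b$ with $m(\pi,\pi')=2^r$. For $r=0$ this holds also when $e=\infty$.
\end{proposition}
\begin{proof}
By Lemma \ref{pairing}(4) and Theorem \ref{basic}(2) it suffices to treat $a=b=re$, the case $a=b=0$ being trivial. Let $\rho$ be a cuspidal representation of $G_e$ of depth zero. It is induced from $\FF^\times GL_e(\mathcal O_\FF)$, on which $\nu$ is trivial, so it is fixed. Suppose that $\sigma_2,\sigma_2'$ have been constructed for $r-1$. Take $\sigma_1=\rho\chi$ and $\sigma_1'=\sigma_1^\vee\nu^{-1/2}$, with $\chi$ in general position. The action of $\varpi\in G_e$ shows that both pairs in Lemma \ref{open orbit} are strongly separated. The products are irreducible, and their multiplicity is $2\cdot2^{r-1}$ by Corollary \ref{rank one}.
\end{proof}

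\section{Lines of length at least two}\label{moving}
Throughout this section $\rho$ is a cuspidal representation of $G_d$ which is not fixed.
\begin{theorem}\label{one}
Let $\pi,\pi'$ be irreducible, with cuspidal supports consisting of unramified twists of $\rho$ and of $\rho^\vee$ respectively. Then $m(\pi,\pi')\leq1$.
\end{theorem}

Take $f$ and $U$ as in Theorem \ref{types}, and let $v:=(\sqrt q)^f$. The specializations $\rho_t$ of $U$ at $x=t\in R^\times$ are the unramified twists of $\rho$, each occurring once, and $\rho_t\nu^{1/2}=\rho_{t/v}$. Thus $v^2\neq1$ and $U$ is projective. By the second adjunction, so is $U^{\times k}$. Let $U'$ be induced from $(\rho^0)^\vee\otimes y^{-(\val\det)/f}$, so that its specialization at $y=u$ is $\rho_u^\vee$. By Theorem \ref{types}(1) and Mackey's formula,
\begin{equation}\label{U}
\begin{gathered}
\Wh(U)\cong R[x^{\pm1}],\qquad\Wh(U')\cong R[y^{\pm1}],\\
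(U\otimes U'\nu^{1/2})_{G_d}\cong R[x^{\pm1},y^{\pm1}]/(x-vy).
\end{gathered}
\end{equation}

\begin{definition}\label{wheel def}
Let $A_{a,b}:=R[x_1^{\pm1},\dots,x_a^{\pm1},y_1^{\pm1},\dots,y_b^{\pm1}]$. Let $s_i$ exchange $x_i$ and $x_{i+1}$, and put
$$\partial_i:=(x_i-x_{i+1})^{-1}(1-s_i),\qquad E_i:=(x_i-v^2x_{i+1})\partial_i.$$
Let $H_a$ be the algebra of operators generated by the $x_i^{\pm1}$ and the $E_i$. Define $E_j'$ and $H_b'$ in the same way using the $y_j$. The \emph{wheels} are the subvarieties
$$\cW(i,j;k):=\{x_i=vy_k,\ y_k=vx_j\},\qquad\cW'(i,j;k):=\{y_i=vx_k,\ x_k=vy_j\},$$
with $i<j$. Let $I_{a,b}\subset A_{a,b}$ be the ideal of functions vanishing on all wheels. Define $\alpha_+:A_{a-1,a-1}\to A_{a,a}$ by
$$\alpha_+(h):=\prod_{j=1}^a(x_1-vy_j)\prod_{i=2}^a(x_i-vy_a)\cdot h(x_2,\dots,x_a;y_1,\dots,y_{a-1}),$$
and define $\alpha_-$ by exchanging the roles of $x$ and $y$.
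\end{definition}

Indicating the variable of each factor by a subscript, put
$$\Pi:=U_{x_1}\times\dots\times U_{x_a},\qquad\Pi':=U'_{y_a}\times\dots\times U'_{y_1},\qquad M_a:=\la\Pi,\Pi'\ra.$$
Then $M_a$ is a module over $\End(\Pi)\otimes\End(\Pi')$, and in particular over $A:=A_{a,a}$. Let $\mathcal R_a:=\prod_{i,j}(x_i-vy_j)$.

\begin{proposition}\label{ideal}
The $A$-module $M_a$ is isomorphic to a unique ideal $J_a\subset A$ which lies in no prime of height one. The submodule $C_0$ corresponds to $\mathcal R_aA$.
\end{proposition}
\begin{proof}
By the Leibniz rule, the non-zero derivatives of $\Pi$ are filtered by the representations $\prod_{i\in S}U_{x_i}\otimes R[x_i^{\pm1}\,|\,i\notin S]$, with $S\subset\{1,\dots,a\}$, and likewise for $\Pi'$. They are projective, so the higher homology in Lemma \ref{pairing}(1) vanishes. Apply Frobenius reciprocity to the products of copies of $U$, the geometric lemma to the products of copies of $U'$, and then \eqref{U}. Projectivity keeps all filtrations exact on coinvariants. We get a finite filtration of $M_a$ with one piece
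$$A/\mathfrak p_w,\qquad\mathfrak p_w:=(x_i-vy_{w(i)}\,|\,i\in S),$$
for each injection $w$ from a subset $S$ into $\{1,\dots,a\}$. The piece for $S=\emptyset$ is the submodule $C_0\cong A$. So $M_a$ is finitely generated, and its associated primes are among the $\mathfrak p_w$.

Choose a zero $(t,u)$ of $\mathfrak p_w$ such that all the $t_i$, and the $u_j$ with $j\notin w(S)$, are distinct modulo $v^\ZZ$. The fiber of $M_a$ there is $\la\prod\rho_{t_i},\prod\rho_{u_j}^\vee\ra$. In each product the factors lie in distinct lines. By Theorem \ref{product} and Corollary \ref{rank one}, the fiber has dimension at most one. The localization of $M_a$ at $(t,u)$ is therefore cyclic, and as it contains that of $C_0$, it is free. Hence no non-zero $\mathfrak p_w$ is an associated prime, and $M_a$ is torsion free of rank one.

Embed $M_a$ in the fraction field of $A$ so that $C_0=A$. The quotient $M_a/A$ has length one at each prime $(x_i-vy_j)$, and vanishes at the other primes of height one. So $J_a:=\mathcal R_aM_a$ is as required. It is unique, and the isomorphism is unique up to a unit, because $A$ is factorial.
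\end{proof}

By Lemma \ref{pairing}(2) we have $M_a\cong\la\Pi'^\theta,\Pi^\theta\ra$, compatibly with endomorphisms. The right hand side is the module $M_a$ attached to $(\rho^\vee)^\theta$, with $x$ and $y$ exchanged. By the uniqueness of $J_a$, any statement about it which is proved for all non-fixed $\rho$ remains true after exchanging $x$ and $y$. We refer to this as \emph{symmetry}.

\begin{proposition}\label{lower}
We have $\alpha_\pm(J_{a-1})\subset J_a$.
\end{proposition}
\begin{proof}
Applying Lemma \ref{pairing}(3) in both arguments gives an $A$-linear map $M_{a-1}[x_1^{\pm1},y_a^{\pm1}]\to M_a$ which is an isomorphism on $C_0$. Inside the fraction field it is multiplication by a unit. Since $\alpha_+$ is multiplication by $\mathcal R_a/\mathcal R_{a-1}$ in these variables, we get $\alpha_+(J_{a-1})\subset J_a$. The other inclusion follows by symmetry.
\end{proof}

\begin{proposition}\label{upper}
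The ideal $J_a$ vanishes on each wheel $\cW(i,i+1;k)$.
\end{proposition}
\begin{proof}
Let $(t,u)$ be a point of this wheel with $t_s\neq vu_j$ for all $s\neq i$ and all $j$. Such points are dense in it, since $v^2\neq1$. We have $\rho_{t_{i+1}}=\rho_{t_i}\nu$. Let $Z\subset\rho_{t_i}\times\rho_{t_{i+1}}$ be as in Theorem \ref{basic}(4), with quotient $Y$. By Frobenius reciprocity $Z^{(d)}$ surjects onto $\rho_{t_i}$, so $Y^{(d)}$ is $0$ or $\rho_{t_{i+1}}$. Inducing with the remaining factors, we get an exact sequence
$$0\to\Pi_Z\to\Pi_t\to\Pi_Y\to0,\qquad\Pi_t:=\rho_{t_1}\times\dots\times\rho_{t_a}.$$

The evaluation $g\mapsto g(t,y)$ is a map from $J_a/(x-t)J_a=\la\Pi_t,\Pi'\ra$ to $R[y_1^{\pm1},\dots,y_a^{\pm1}]$. As in the proof of Proposition \ref{ideal}, a quotient of $\prod_{s\in S}\rho_{t_s}$ in a derivative contributes a module supported where every $t_s$, $s\in S$, equals some $vy_j$. More generally, the action of $\varpi$ shows that any piece with positive degree and a first argument of finite length is a torsion module. Since $\Wh(\Pi_Z)=0$, the module $\la\Pi_Z,\Pi'\ra$ is torsion. So the evaluation factors through $\la\Pi_Y,\Pi'\ra$.

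The derivatives of $\Pi_Y$ are filtered by quotients of products $\prod_{s\in S}\rho_{t_s}$ with $S\neq\{i\}$. By the choice of $u$, the localization of $\la\Pi_Y,\Pi'\ra$ at $u$ is thus generated by the image of $C_0$. So locally at $u$, each $g(t,y)$ with $g\in J_a$ is a multiple of $\mathcal R_a(t,y)$, which vanishes at $u$.
\end{proof}

\begin{proposition}\label{identify}
We have $J_a=I_{a,a}$, and the images of $\End(\Pi)$ and $\End(\Pi')$ in $\End_R(J_a)$ are $H_a$ and $H_a'$.
\end{proposition}
\begin{proof}
The operator $\mathsf T$ commutes with symmetric polynomials. So it acts on $\Wh(U\times U)\cong R[x_1^{\pm1},x_2^{\pm1}]$ as $\lambda+\mu\partial_1$, for some Laurent polynomials $\lambda,\mu$. Then $\mathsf T_i$ acts on $C_0=\mathcal R_aA$ by the same formula in $x_i,x_{i+1}$, up to conjugation by a unit. As it commutes with $\mathcal R_a$, it acts in this way on all of $J_a$.

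The commutator $[\mathsf T,x_1]$ acts as $\mu s_1$. By the Bernstein relations, its square is a unit times $(x_1-v^2x_2)(x_2-v^2x_1)$. So up to a unit $\mu$ is one of these two factors. By Proposition \ref{lower}, $J_1$ contains $x_1-vy_1$ and $y_1-vx_1$, hence $1$, and $J_2$ contains
$$g=(x_1-vy_1)(x_1-vy_2)(x_2-vy_2).$$
Therefore $\mu\partial_1g=\mu\cdot(x_1-vy_2)(x_2-vy_2)$ lies in $J_2$, and vanishes on $\cW(1,2;1)$. So $\mu$ is a unit times $x_1-v^2x_2$. This proves the claim about $\End(\Pi)$, and that about $\End(\Pi')$ follows by symmetry.

Suppose that $J_a$ vanishes on $\cW(i,j;k)$, with $j<a$. For $g\in J_a$, both $g$ and $E_jg$ vanish there, hence so does $s_jg$. Thus $J_a$ vanishes on $\cW(i,j+1;k)$. By Proposition \ref{upper} and symmetry, $J_a\subset I_{a,a}$. The opposite inclusion follows by induction on $a$ from Proposition \ref{lower} and Theorem \ref{algebra}(2).
\end{proof}

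\begin{proof}[Proof of Theorem \ref{one}]
Multiplying by twists of $\rho$ or $\rho^\vee$ in general position, we may assume that both cuspidal supports have $a$ members. Then $\pi,\pi'$ are quotients of $\Pi,\Pi'$, and $L:=\Hom(\Pi,\pi)^*$ and $L':=\Hom(\Pi',\pi')^*$ are simple modules. A functional $\beta$ on $\la\pi,\pi'\ra$ defines a module map
$$B_\beta:M_a\to L\otimes L',\qquad B_\beta(g)(\phi,\phi'):=\beta\big(\la\phi,\phi'\ra(g)\big).$$
Non-zero maps $\phi,\phi'$ are surjective, so $\beta\mapsto B_\beta$ is injective. If some $\beta$ is non-zero, the simple module $L\otimes L'$ is a quotient of $M_a$. By Proposition \ref{identify}, $L$ and $L'$ are then simple modules over $H_a$ and $H_a'$, and Theorem \ref{algebra}(3) applies.
\end{proof}

\section{Lines of length one}\label{fixed}
In this section $\rho$ is a fixed cuspidal representation of $G_d$.
\begin{theorem}\label{two}
Let $\pi,\pi'$ be irreducible, with cuspidal supports consisting of $a$ copies of $\rho$ and of $b$ copies of $\rho^\vee\nu^{-1/2}$. Then $m(\pi,\pi')\leq2^{\min(a,b)}$.
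\end{theorem}

Now $q^f=1$, so $\End(U^{\times a})=R[x_1^{\pm1},\dots,x_a^{\pm1}]\rtimes S_a$. Let $\Theta_a:=\rho^{\times a}$, the quotient of $U^{\times a}$ by the $x_i-1$. Theorem \ref{types}(4) gives $\End(\Theta_a)=R[S_a]$. It also shows that $D:=\Hom(\Theta_a,\pi)$, being a non-zero submodule of $\Hom(U^{\times a},\pi)$, is a simple right $S_a$-module. The action of $S_j\times S_k$ on $\Theta_{j+k}$ is induced from the actions on $\Theta_j$ and $\Theta_k$. Replacing $\mathsf T$ by $-\mathsf T$ if necessary, we may assume that $S_a$ acts trivially on the line $\Wh(\Theta_a)$.

Let $S_b$ act on $\Theta_b^\vee=(\rho^\vee)^{\times b}$ by the contragredient action, and put $\pi'':=\pi'\nu^{1/2}$ and $D':=\Hom(\Theta_b^\vee,\pi'')$. These have the same properties. Indeed, the triviality of the action on $\Wh(\Theta_b^\vee)$ is automatic if $\ell=2$, and otherwise follows from Theorem \ref{basic}(3), applied to the two eigenspaces of $S_2$ in $\Theta_2$.

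Let $L:=D^*$, $L':=D'^*$ and $\sN_j:=\sum_{w\in S_j}w$. Write $a=j+k$ and $b=j'+k$, with $S_k$ acting on the last $k$ letters in both $S_a$ and $S_b$.

\begin{proposition}\label{layer}
The space $\Hom_{G_{kd}}(\pi^{(jd)}\otimes\pi''^{(j'd)},R)$ embeds in $(\sN_jL\otimes\sN_{j'}L')^{S_k}$.
\end{proposition}
\begin{proof}
Let $\sr$ denote the Jacquet functor to a Levi subgroup with all blocks of size $d$. The representation $\sr\Theta_a$ has length $a!$. By the second adjunction $\Hom(\rho^{\otimes a},\sr\Theta_a)=\End(\Theta_a)$, so
\begin{equation}\label{regular}
\sr\Theta_a\cong\rho^{\otimes a}\otimes R[S_a].
\end{equation}
In particular $\sr\pi$ is a direct sum of copies of $\rho^{\otimes a}$. Let $X:=r_{kd,jd}\pi$. By the two adjunctions, the cuspidal support of an irreducible subrepresentation or quotient of $X$ consists of copies of $\rho$. So $\sr$ kills no non-zero subrepresentation or quotient of $X$.

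The second adjunction identifies each $u\in D$ with a map $\tilde u:\Theta_k\otimes\Theta_j\to X$. Applying $\Wh$ to the second block gives $\varphi(u):\Theta_k\to\pi^{(jd)}$, with $\varphi(uw)=\varphi(u)w$ for $w\in S_k$. We need two properties of these maps.

First, their images span $\pi^{(jd)}$. Indeed, let $X_0$ be the sum of the images of the $\tilde u$. Every map $\Theta_k\otimes\Theta_j\to X$ lands in $X_0$, so every map $\rho^{\otimes a}\to\sr X$ lands in $\sr X_0$. Hence $\sr(X/X_0)=0$ and $X_0=X$.

Second, $\varphi(u)=0$ if $u\sN_j=0$. Indeed, let $\Gamma:=\Theta_j^{S_j}$. Exactness of $\Wh$ gives $\Wh(\Gamma)=\Wh(\Theta_j)$, and \eqref{regular} gives $\sr(\Gamma/\sN_j\Theta_j)=0$. If $u\sN_j=0$, then $\tilde u(\Theta_k\otimes\Gamma)$ is a subrepresentation of $X$ killed by $\sr$. It is therefore zero, and so is $\varphi(u)$.

The same holds for $u'\in D'$. An invariant pairing $\beta$ gives elements
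$$\beta\circ(\varphi(u)\otimes\varphi(u'))\in\Hom_{G_{kd}}(\Theta_k\otimes\Theta_k^\vee,R)=R[S_k],$$
which determine $\beta$ by the first property. Replacing $(u,u')$ by $(uw,u'w')$, with $w,w'\in S_k$, replaces such an element $h$ by $w'^{-1}hw$. So its coefficient at the identity is a form $\xi\in(L\otimes L')^{S_k}$ which determines $\beta$. By the second property $\xi\in\sN_jL\otimes\sN_{j'}L'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Let $V,V'$ be $R$-vector spaces of dimension $a+b$. Consider the non-zero polynomial representations
$$\cT:=\sN_a(V^{\otimes a}\otimes L),\qquad\cT':=\sN_b(V'^{\otimes b}\otimes L')$$
of $GL(V)$ and $GL(V')$. Choose simple quotients $F(\lambda)$ and $F'(\mu)$ of them. Their highest weights $\lambda,\mu$ are partitions of $a,b$.

Fix $k$, and let $K:=S_j\times S_{j'}\times S_k\subset S_a\times S_b$, with $S_k$ embedded diagonally. An element $\xi\in(\sN_jL\otimes\sN_{j'}L')^{S_k}$ defines a map $B$ from $\mathcal N:=R[(S_a\times S_b)/K]$ to $L\otimes L'$. Let $\tilde B$ be the restriction of $1\otimes1\otimes B$ to
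$$\Omega_k:=(V^{\otimes a}\otimes V'^{\otimes b}\otimes\mathcal N)^{S_a\times S_b}\cong\Gamma^jV\otimes\Gamma^{j'}V'\otimes\Gamma^k(V\otimes V'),$$
where $\Gamma^i$ is the divided power.

We claim that $\tilde B$ takes values in $\cT\otimes\cT'$. An $S_a$-invariant vector is a sum of vectors $\sum_{w\in S_a/S_j}w(t\otimes t'\otimes z)$, where $z$ is in the $S_b$-orbit of the coset $K$ and $t$ is $S_j$-invariant. We have $B(z)=\sN_j\eta$ for some $\eta\in L\otimes L'$, so the image of such a vector is $\sN_a(t\otimes t'\otimes\eta)$. Thus the image of $\tilde B$ lies in $\cT\otimes(V'^{\otimes b}\otimes L')$. In the same way it lies in $(V^{\otimes a}\otimes L)\otimes\cT'$, and the claim follows.

If $\xi\neq0$ then $B$ is surjective, since $L\otimes L'$ is simple. Applying $\sN_a\sN_b$, we see that $\tilde B$ is onto $\cT\otimes\cT'$. Hence $(\sN_jL\otimes\sN_{j'}L')^{S_k}$ embeds in $\Hom(\Omega_k,F(\lambda)\otimes F'(\mu))$.

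Write $\Delta(\gamma),\Delta'(\gamma)$ for the Weyl modules, which have simple heads $F(\gamma),F'(\gamma)$. The module $\Gamma^k(V\otimes V')$ is filtered by the $\Delta(\gamma)\otimes\Delta'(\gamma)$ with $|\gamma|=k$, each once (the Cauchy formula of \cite{ABW}). The module $\Delta(\gamma)\otimes\Gamma^jV$ is filtered by the $\Delta(\delta)$ such that $\delta/\gamma$ is a horizontal strip of size $j$, each once (\cite[II.4.21]{Ja} and Pieri's rule). Summing over $k$, and using Lemma \ref{pairing}(1) and Proposition \ref{layer}, we get
$$m(\pi,\pi')\leq\#\{\gamma\,|\,\lambda/\gamma\text{ and }\mu/\gamma\text{ are horizontal strips}\}.$$
This is at most $\prod_i(\lambda_i-\lambda_{i+1}+1)\leq2^{\lambda_1}\leq2^a$, and likewise at most $2^b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The bound $2^c$ follows from Theorems \ref{product}, \ref{one} and \ref{two}. If a cuspidal representation of $G_d$ is fixed, comparing central characters gives $q^d=1$, so $e\mid d$. Hence $c\leq\lfloor\min(a,b)/e\rfloor$. The resulting bound is attained by Proposition \ref{examples}.
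\end{proof}
Theorems \ref{goal} and \ref{sharp} follow by Lemma \ref{pairing}(2). Corollary \ref{iwahori} follows because a character of $G_1$ is fixed only when $q=1$ in $R$.

\appendix
\section{The wheel ideal}\label{wheels}
We keep the notation of Definition \ref{wheel def}, where $v\in R^\times$ is now any element with $v^2\neq1$. This appendix is independent of the rest of the paper. Its goal is:
\begin{theorem}\label{algebra}
\leavevmode
\begin{enumerate}
\item The ideal $I_{a,b}$ is stable under $H_a\otimes H_b'$.
\item For $a\geq1$, the $H_a\otimes H_a'$-module $I_{a,a}$ is generated by $\alpha_+(I_{a-1,a-1})$ and $\alpha_-(I_{a-1,a-1})$.
\item For simple finite-dimensional modules $L,L'$ over $H_a,H_b'$ we have
$$\dim\Hom_{H_a\otimes H_b'}(I_{a,b},L\otimes L')\leq1.$$
\end{enumerate}
\end{theorem}

Part (1) is immediate. The factor $x_i-v^2x_{i+1}$ of $E_i$ vanishes on $\cW(i,i+1;k)$. Any other wheel is sent to a wheel by $s_i$, and is not contained in $\{x_i=x_{i+1}\}$.

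The operators $T_i:=E_i-1$ are the Demazure--Lusztig operators. They satisfy the braid relations and $(T_i+1)(T_i-v^2)=0$. Put $D_k:=\prod_{i<j\leq k}(x_i-v^2x_j)$. We use the standard identity
$$\eps_k:=\sum_{w\in S_k}T_w=D_k\prod_{i<j\leq k}(x_i-x_j)^{-1}\sum_{w\in S_k}\operatorname{sgn}(w)\,w.$$
(Both sides change sign under right multiplication by $s_1,\dots,s_{k-1}$, and they have the same coefficient at the longest element.) Let $\Lambda_k$ be the ring of symmetric Laurent polynomials in $x_1,\dots,x_k$. Define $D_l',\eps_l',\Lambda_l'$ using $y$.

\begin{definition}
For $h\in A_{a-k,b-l}$ put
$$\iota_{k,l}(h):=D_kD_l'\prod_{i\leq k,\,j>l}(x_i-vy_j)\prod_{j\leq l,\,i>k}(y_j-vx_i)\cdot h(x_{k+1},\dots,x_a;y_{l+1},\dots,y_b).$$
For $k\leq m\leq a$ and $l\leq n\leq b$, let $I(k,l;m,n)$ be the set of $g\in I_{a,b}$ such that:
\begin{itemize}
\item $g=D_kD_l'g_0$, with $g_0\in A_{a,b}$ symmetric in $x_1,\dots,x_k$ and in $y_1,\dots,y_l$;
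\item $g$ is divisible by $x_i-vy_j$ for $i\leq k$, $j>n$, and by $y_j-vx_i$ for $j\leq l$, $i>m$.
\end{itemize}
It is a module over the algebra $H(k,l;m,n)$ generated by $\Lambda_k$, $\Lambda_l'$, the $x_i^{\pm1}$ with $i>k$, the $y_j^{\pm1}$ with $j>l$, the $E_i$ with $k<i<m$, and the $E_j'$ with $l<j<n$.
\end{definition}

The factor in front of $h$ vanishes on each wheel which involves one of $x_1,\dots,x_k,y_1,\dots,y_l$, and on no other wheel. Hence
\begin{equation}\label{base}
I(k,l;k,l)=\Lambda_k\Lambda_l'\cdot\iota_{k,l}(I_{a-k,b-l}).
\end{equation}

\begin{proposition}\label{key}
The $H(k,l;m,n)$-module $I(k,l;m,n)$ is generated by the spaces $\iota_{k',l'}(I_{a-k',b-l'})$ with $k\leq k'\leq m$ and $l\leq l'\leq n$.
\end{proposition}
\begin{proof}
These spaces lie in $I(k,l;m,n)$. Let $N$ be the submodule they generate. We use induction on $a+b$, and then on $m+n$. The case $(m,n)=(k,l)$ is \eqref{base}. Exchanging $x$ and $y$ if necessary, assume $n>l$. If $k=0$ then $I(k,l;m,n)=I(k,l;m,n-1)$, so assume $k\geq1$.

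Substitute $x_1=vz$ and $y_n=z$ in $g\in I(k,l;m,n)$. The result is divisible by
$$Q:=\prod_{i>1}(z-vx_i)\prod_{j<n}(y_j-v^2z)\prod_{j>n}(z-y_j).$$
The three products come from the wheels $\cW(1,i;n)$, the wheels $\cW'(j,n;1)$, and the divisibility conditions. Let $\res(g)$ be the quotient. Every factor of $Q$ involves $z$, and $Q$ is symmetric in $x_2,\dots,x_a$ and in $y_1,\dots,y_{n-1}$. So $\res(g)$ inherits all the conditions on the remaining variables. After renumbering them we get a map
$$\res:I(k,l;m,n)\to I(k-1,l;m-1,n-1)[z^{\pm1}]\subset A_{a-1,b-1}[z^{\pm1}].$$
Since $g_0$ is symmetric, its kernel is $I(k,l;m,n-1)$, which lies in $N$ by induction. It remains to show that $\res(N)$ is the whole target.

The map $\res$ commutes with the operators which involve neither $x_1$ nor $y_n$. It turns $y_n$ into $z$, and the image of $\Lambda_k$ together with $z^{\pm1}$ generates $\Lambda_{k-1}[z^{\pm1}]$. So $\res(N)$ is a module over $H(k-1,l;m-1,n-1)[z^{\pm1}]$. By induction it suffices to prove that, for $k\leq k'\leq m$, $l\leq l'<n$ and $h\in I_{a-k',b-l'-1}$,
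\begin{equation}\label{lead}
\res\big(E'_{n-1}\cdots E'_{l'+1}\,\iota_{k',l'+1}(h)\big)\in v^\ZZ\cdot\iota_{k'-1,l'}(h).
\end{equation}
The function $\phi:=\iota_{k',l'+1}(h)$ vanishes on $x_1=vy_j$ for $j>l'+1$. So after the substitution only the term which uses the transposition in each $E_j'$ survives. It is
$$\prod_{l'<j<n}\frac{y_j-v^2z}{z-y_j}\cdot\phi(vz,x_2,\dots,x_a;\,y_1,\dots,y_{l'},z,y_{l'+1},\dots,\widehat{y_n},\dots,y_b).$$
The factors of $\phi$ which involve $z$ are
$$\prod_{1<i\leq k'}(vz-v^2x_i)\prod_{i>k'}(z-vx_i)\prod_{j\leq l'}(y_j-v^2z)\prod_{j>l',\,j\neq n}(vz-vy_j),$$
and the others make up $\iota_{k'-1,l'}(h)$. This proves \eqref{lead}.
\end{proof}

\begin{proposition}\label{norm}
We have $\iota_{k,l}(I_{a-k,b-l})\subset\eps_kI_{a,b}\cap\eps_l'I_{a,b}$.
\end{proposition}
\begin{proof}
We show by induction on $l$, for all $k$, that each $g\in I_{k,l}$ of the form $D_kg_0$, with $g_0$ symmetric in $x$, lies in $\eps_kI_{k,l}$. This is trivial for $k=0$, and for $l=0$ we have $g=\eps_k(x_1^{k-1}x_2^{k-2}\cdots x_{k-1}g_0)$.

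Let $k,l\geq1$. Use the map $\res$ with $x$ and $y$ exchanged: substitute $y_1=vz$, $x_k=z$ and divide by $\prod_{j>1}(z-vy_j)\prod_{i<k}(x_i-v^2z)$. The coefficients of $\res(g)\in I_{k-1,l-1}[z^{\pm1}]$ are products of $D_{k-1}$ with functions symmetric in $x$. By induction $\res(g)=\eps_{k-1}h$, with $h\in I_{k-1,l-1}[z^{\pm1}]$. Put $\phi:=\iota_{1,1}(h)|_{z=y_1/v}\in I_{k,l}$. It vanishes on $y_1=vx_i$ for $i>1$. So only the terms of $\eps_k\phi$ with $x_k$ in the first argument survive the substitution, and the formula for $\eps_k$ gives
$$\res(\eps_k\phi)=v^{k-1}\eps_{k-1}h.$$
Thus $g-v^{1-k}\eps_k\phi$ has the same form as $g$ and vanishes on $y_1=vx_k$. It is therefore $\prod_i(y_1-vx_i)\cdot g_1$, where $g_1\in I_{k,l-1}[y_1^{\pm1}]$ again has this form. By induction $g_1\in\eps_kI_{k,l-1}[y_1^{\pm1}]$. As $\iota_{0,1}$ commutes with $\eps_k$, we get $g\in\eps_kI_{k,l}$.

In particular $D_kD_l'=\eps_k\psi$ for some $\psi\in I_{k,l}$. Replacing $D_kD_l'$ by $\psi$ in the definition of $\iota_{k,l}(h)$ gives an element of $I_{a,b}$, and $\eps_k$ sends it to $\iota_{k,l}(h)$. The argument for $\eps_l'$ is the same.
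\end{proof}

\begin{proof}[Proof of Theorem \ref{algebra}]
We prove (3) by induction on $a+b$, the case $a=b=0$ being trivial. Let $k$ and $l$ be maximal with $\eps_kL\neq0$ and $\eps_l'L'\neq0$. Since $\eps_1=\eps_1'=1$, we have $k+l>0$. The space $\eps_kL$ is a module over $\Lambda_k\otimes H_{a-k}$, where $H_{a-k}$ acts through the last variables. Choose a simple quotient $L_1$ of it. By Schur's lemma $\Lambda_k$ acts on $L_1$ by scalars, so $L_1$ is simple over $H_{a-k}$. Choose a quotient $L_1'$ of $\eps_l'L'$ in the same way.

Let $B:I_{a,b}\to L\otimes L'$ be a module map. By Proposition \ref{norm}, $B\circ\iota_{k',l'}$ takes values in $\eps_{k'}L\otimes\eps'_{l'}L'$. In particular it vanishes if $k'>k$ or $l'>l$, and $B\circ\iota_{k,l}$ induces an $H_{a-k}\otimes H'_{b-l}$-module map
$$B_1:I_{a-k,b-l}\to L_1\otimes L_1'.$$
If $B\neq0$ then $B$ is surjective, and Proposition \ref{key} gives
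$$\eps_kL\otimes\eps_l'L'=B(\eps_k\eps_l'I_{a,b})\subset B(I(k,l;a,b))=\Lambda_k\Lambda_l'\cdot B(\iota_{k,l}(I_{a-k,b-l})).$$
Hence $B_1\neq0$. So the linear map $B\mapsto B_1$ is injective, and (3) follows.

For (2), take $(k,l;m,n)=(1,0;1,n)$ in the proof of Proposition \ref{key}. We have $I(1,0;1,b)=I_{a,b}$, the target of $\res$ is $I_{a-1,b-1}[z^{\pm1}]$, and \eqref{lead} is needed only for $(k',l')=(1,0)$. So for $a\geq1$ the $H_a\otimes H_b'$-module $I_{a,b}$ is generated by $\iota_{1,0}(I_{a-1,b})$ and, if $b\geq1$, by $\iota_{1,1}(I_{a-1,b-1})$.

Consider words in three letters $\mathsf X,\mathsf Y,\mathsf B$. Reading from the left, give each $\mathsf X$ the next $x$-variable, each $\mathsf Y$ the next $y$-variable, and each $\mathsf B$ one of each. For a word $s$, let $g_s$ be the product of $u-vu'$ over all pairs of variables $u,u'$ of different kinds, with $u$ in an earlier letter than $u'$. Then $g_{\mathsf Xs}=\iota_{1,0}(g_s)$ and $g_{\mathsf Bs}=\iota_{1,1}(g_s)$, so by induction the $g_s$ generate $I_{a,b}$. The identity
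$$T_i(x_i-vy_j)=v(y_j-vx_{i+1})$$
and the invertibility of $T_i$ show that exchanging adjacent letters $\mathsf X,\mathsf B$ does not change the module generated by $g_s$. The same holds for $\mathsf Y,\mathsf B$. The induction only produces words in which all the letters $\mathsf Y$ come last. Hence $I_{a,a}$ is generated by the $g_s$ with $s=\mathsf X^{a-k}\mathsf B^k\mathsf Y^{a-k}$.

Let $N\subset I_{a,a}$ be the submodule generated by the images of $\alpha_\pm$. It contains $g_{\mathsf Xs\mathsf Y}=\alpha_+(g_s)$ and $g_{\mathsf Ys\mathsf X}=\alpha_-(g_s)$, and in particular the generators with $k<a$. Taking $s=\mathsf B^{a-1}$ and exchanging letters, we see that it also contains
$$g_{\mathsf B^{a-1}\mathsf X\mathsf Y}=(x_a-vy_a)\,g_{\mathsf B^a},\qquad g_{\mathsf B^{a-1}\mathsf Y\mathsf X}=(y_a-vx_a)\,g_{\mathsf B^a}.$$
Since $(x_a-vy_a)+v(y_a-vx_a)=(1-v^2)x_a$ is a unit, $g_{\mathsf B^a}\in N$. So $N=I_{a,a}$.
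\end{proof}

\end{document}
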